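# The 3k−4 theorem in groups without small subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamidoune extended Vosper's theorem, which describes the pairs with $|AB|=|A|+|B|-1$, to all groups without small subgroups. For large sets we extend this to the whole range $|AB|\le |A|+|B|+\min(|A|,|B|)-4$, which is best possible. In particular, Freiman's $3k-4$ conjecture for torsion-free groups holds for all $k$ above an absolute constant. We also lower the threshold $32(k+3)^6$ in a theorem of Böröczky, Pálfy and Serra to $486(k+3)^2$, which is the optimal order.

## 1. Introduction

Let $p(G)$ be the least order of a nontrivial subgroup of the group $G$, so $p(G)=\infty$ if $G$ is torsion-free. For finite nonempty $A,B\subset G$ put
$$d(A,B)=|AB|-|A|-|B|.$$
A *progression with $\ell$ terms* is a set $\{ag^ib:0\le i<\ell\}$. Writing $d=d(A,B)$, we call $(A,B)$ a *progression pair* if there are $a,b,g\in G$ with
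$$A\subset\{ag^i:0\le i\le |A|+d\},\qquad B\subset\{g^ib:0\le i\le |B|+d\}.$$

### Previous results

Hamidoune's inverse theorem for arbitrary groups [H, Proposition 20 and Corollary 21] contains theorems of Vosper, Brailovsky–Freiman and Károlyi.

**Theorem (Hamidoune).** *Let $L=\langle BB^{-1}\rangle$. If $\min(|A|,|B|,|L|-|AB|)\ge2$, $p(G)\ge|B|$ and $d(A,B)=-1$, then $(A,B)$ is a progression pair.*

DeVos [D] later classified the pairs with $d<0$ in all groups. Much larger $d$ can be handled in $\mathbb Z$ and $\mathbb Z/p\mathbb Z$; see [G].

Freiman conjectured that a subset $A$ of a torsion-free group with $|A^2|\le3|A|-4$ lies in a progression with at most $2|A|-3$ terms; see [BPS, Conjecture 1]. This is known for ordered groups [FHLM]. Hamidoune, Lladó and Serra [HLS] treated $d\le0$ in torsion-free groups, and Abdollahi and Jafari [AJ] treated $d\le1$ in unique product groups.

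The strongest result I know for general torsion-free groups is due to Böröczky, Pálfy and Serra [BPS]. If $A$ is not in a left coset of a cyclic subgroup and $|B|>32(k+3)^6$, then $d(A,B)>k$. They obtained a cubic threshold in unique product groups, and showed that the threshold must be at least quadratic. Their theorem gives Freiman's conclusion when
$$|A^2|\le 2|A|+2^{-5/6}|A|^{1/6}-3.$$

### New results

**Theorem 1.** *There is an absolute constant $K$ with the following property. Let $A,B$ be finite subsets of a group $G$, let $L=\langle BB^{-1}\rangle$, and let $n=\min(|A|,|B|,|L|-|AB|)$. If*
$$n\ge K,\qquad p(G)\ge K|B|,\qquad d(A,B)\le n-4,$$
*then $(A,B)$ is a progression pair.*

The example $A=B=\{0,1\}\times\{1,\dots,m\}\subset\mathbb Z^2$ shows that $n-4$ cannot be replaced by $n-3$.

**Theorem 2.** *Let $A,B$ be finite subsets of a torsion-free group, and let $k\ge0$ be an integer. If $A$ is not in a left coset of a cyclic subgroup and $|B|>486(k+3)^2$, then $|AB|>|A|+|B|+k$.*

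**Corollary 3.** *There is an absolute constant $K'$ such that, in any torsion-free group, finite nonempty sets with $\max(|A|,|B|)\ge K'$ and*
$$|AB|\le|A|+|B|+\min(|A|,|B|)-4$$
*form a progression pair. In particular, if $|A|\ge K'$ and $|A^2|\le3|A|-4$, then $A\subset\{ag^i:0\le i\le|A^2|-|A|\}$ for some $a,g$ with $aga^{-1}=g^{\pm1}$.*

The definition of a progression in [BPS] asks that $a$ and $g$ commute. The conjecture has to allow the minus sign as well: if $aga^{-1}=g^{-1}$, then $A=\{a,ag,\dots,ag^{k-1}\}$ has $|A^2|=2k-1$.

In the language of [H], recalled in (T3) below, we obtain the following.

**Corollary 4.** *Let $1\in S\subset G$, where $S$ is finite and $k$-separable and $K\le k\le|S|\le p(G)/K$. If $\kappa_k(S)\le|S|+k-4$, then $S$ lies in a progression with $\kappa_k(S)+1$ terms, and every $k$-atom of $S$ has exactly $k$ elements.*

The constants $K,K'$ are ineffective, because the proof uses the Breuillard–Green–Tao theorem. Freiman's conjecture for $|A|<K'$ is not settled here. Theorem 1 also does not recover Hamidoune's theorem when $n<K$ or $p(G)<K|B|$.

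Sections 3 and 4 use atoms to prove Theorem 2 and to reduce Theorem 1 to sets of comparable size. Section 5 proves the finite inequalities needed later. Section 6 covers $A$ and $B$ by boundedly many translates of one progression. Section 7 shows that one translate of a suitable progression suffices.

## 2. Quoted results

In (T1)–(T4), $X,Y,S$ are finite and nonempty. We use the symmetry $(X,Y)\mapsto(Y^{-1},X^{-1})$ freely. We also translate $X$ on the left and $Y$ on the right when convenient.

**(T1)** [H, Proposition 20(i)] If $|Y|\le p(G)$ and $|XY|<|\langle YY^{-1}\rangle|$, then $|XY|\ge|X|+|Y|-1$. In particular this inequality holds whenever $|XY|<p(G)$.

Under either hypothesis, splitting $X$ gives the following for any subgroup $N$:

> **(1)** If $Y$ lies in one right coset of $N$ and $X$ meets at least two left cosets of $N$, then $d(X,Y)\ge|Y|-2$.

**(T2)** (Olson, Hamidoune; [H, Proposition 15].) If $\langle YY^{-1}\rangle$ is infinite, then $|XY|\ge|X|+|Y|/2$. If equality holds for some $X$, then $Y$ is the union of two right cosets of a finite subgroup.

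**(T3)** Let $1\in S$ and $L=\langle S\rangle$. The set $S$ is *$n$-separable* if some finite $X\subset L$ has $|X|\ge n$ and $|L\setminus XS|\ge n$. The minimum of $|XS|-|X|$ over such $X$ is $\kappa_n(S)$. A smallest minimiser is an *$n$-atom*.

If $L$ is finite, then $\kappa_n(S)=\kappa_n(S^{-1})$. If $L$ is infinite, or if the $n$-atoms of $S$ are no larger than those of $S^{-1}$, then distinct $n$-atoms of $S$ share at most $n-1$ elements [H, Lemma 5 and Theorem 9].

**(T4)** (Freiman, Lev–Smeliansky, Stanchescu, Bardaji–Grynkiewicz; [G, Theorem 7.1].) If $X,Y\subset\mathbb Z$ and $d(X,Y)\le\min(|X|,|Y|)-4$, then $(X,Y)$ is a progression pair. Moreover $X+Y$ contains a progression with the same difference and $|X|+|Y|-1$ terms.

**(T5)** (Justin; Wilkie–van den Dries [WD].) In a finitely generated group that is not virtually cyclic, a word ball of radius $r$ has at least $(r+1)(r+2)/2$ elements. Recall also that a torsion-free virtually cyclic group is cyclic.

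**(T6)** Suppose $|A|,|B|\ge n$ and $|AB|=O(n)$. By [T, Theorem 4.6], there is an $O(1)$-approximate group $H$ with $A\subset XH$, $B\subset HX$, $|X|=O(1)$, and $|H^j|=O_j(n)$ for each $j$. By [BGT, Theorem 2.10], $H^4$ contains a coset nilprogression of size $\gg n$ and rank $r=O(1)$, in $C$-normal form with $C=O(1)$.

If $p(G)>|H^4|$, the finite subgroup of this coset nilprogression is trivial. We then have $u_1,\dots,u_r$ generating a nilpotent group, and positive reals $N_1,\dots,N_r$, such that:

- (a) $\prod_i(2\lfloor N_i\rfloor+1)\gg n$;
- (b) the products $u_1^{k_1}\cdots u_r^{k_r}$ with $|k_i|\le N_i/C$ are distinct and lie in $H^4$;
- (c) for $i<j$, the commutator $[u_i,u_j]$ is a word in the $u_k^{\pm1}$, $k>j$, in which $u_k^{\pm1}$ occurs at most $CN_k/(N_iN_j)$ times.

**(T7)** (Green–Ruzsa [GR], with properness from Tao–Vu [TV].) Let $S\ni0$ be a finite subset of an abelian group with $|S+S|=O(|S|)$. Then $S\subset F+\phi(R)$, where $F$ is a finite subgroup, $R$ is a box in $\mathbb Z^{O(1)}$, $\phi$ is a homomorphism injective on $R+R$, and $|F||R|=O(|S|)$.

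## 3. Atoms and the proof of Theorem 2

Put
$$E(S)=\sum_g|S\cap gS|^2=\sum_g|S\cap Sg|^2.$$
The two sums agree because $s_1s_2^{-1}=s_3s_4^{-1}$ is equivalent to $s_3^{-1}s_1=s_4^{-1}s_2$. In particular $E(S)=E(S^{-1})$.

The equation $xy=x'y'$, with $x,x'\in X$ and $y,y'\in Y$, has $\sum_g|X\cap Xg||Y\cap gY|$ solutions. Two applications of Cauchy–Schwarz therefore give
$$|XY|\ge\frac{|X|^2|Y|^2}{\sqrt{E(X)E(Y)}}.\tag{2}$$

**Lemma 5.** *Let $1\in S$ and $X\subset L=\langle S\rangle$ be finite sets with $|X|,|L\setminus XS|\ge n$ and $|XS|-|X|<p(G)$. Then there are $S'\in\{S,S^{-1}\}$ and a finite set $U$ with $1\in U\subset L$ such that*
$$|U|,\ |L\setminus US'|\ge n,\qquad d(U,S')\le d(X,S),\qquad E(U)\le n|U|^2.$$
*If $L$ is infinite, we may take $S'=S$.*

*Proof.* Choose $S'$ for which the intersection property in (T3) holds. Let $U\ni1$ be an $n$-atom of $S'$. Only the bound on $E(U)$ needs proof.

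The set $US'\setminus U$ is nonempty, since $S'$ generates $L$ and $U\ne L$. It has fewer than $p(G)$ elements, so no $g\ne1$ stabilises it on the left. Hence $gU\ne U$ for $g\ne1$, and (T3) gives $|U\cap gU|\le n-1$. Since $\sum_g|U\cap gU|=|U|^2$, we get $E(U)\le|U|^2+(n-1)|U|^2$. ∎

**Proof of Theorem 2.** Put $n=k+3$. Suppose that $d(A,B)\le k$, and assume $1\in A\cap B$. We first find a set $U\ni1$ with
$$\langle U\rangle\text{ not cyclic},\qquad |U|\le4n+k,\qquad d(U,B)\le k.$$

If $|A|\le n$, take $U=A$. Otherwise (1) gives $A\subset L=\langle B\rangle$, so $L$ is not cyclic. Lemma 5 gives $U\subset L$ with $|U|\ge n$, $d(U,B)\le k$ and $E(U)\le n|U|^2$. As $k<|U|-2$, (1) gives $\langle U\rangle=L$.

As in [H] and [BPS], we now take an atom of the atom. Apply Lemma 5 to $X=B^{-1}$ and $S=U^{-1}$, with $4n$ in place of $n$. This gives $V$ with $|V|\ge4n$, $d(V,U^{-1})\le k$ and $E(V)\le4n|V|^2$. By (2),
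$$\frac{|U||V|}{2n}\le|U|+|V|+k.$$
Dividing by $|V|\ge4n$ gives $|U|\le4n+k$, as required.

We finish with the averaging argument of Coulhon and Saloff-Coste [CS]. For $u\in U\cup U^{-1}$ we have $|uB\setminus B|\le|UB|-|B|<6n$. By (T5), the ball of radius $r=\lfloor\sqrt{6|B|}\rfloor$ in these generators has at least $3|B|$ elements. Since $\sum_g|B\cap gB|=|B|^2$, it contains some $g$ with $|B\cap gB|\le|B|/3$. The function $g\mapsto|gB\setminus B|$ is subadditive, so
$$\tfrac23|B|\le6n\sqrt{6|B|}.$$
Thus $|B|\le486n^2$, a contradiction. ∎

**Lemma 6.** *Suppose $|U|,|V|\ge n\ge5$, $E(U)\le n|U|^2$, $d(U,V)\le n$ and $p(G)\ge2|V|$. Then $|U|\le80|V|$.*

*Proof.* Put $v=|V|$ and $T=\{g:|gV\setminus V|<v/8\}$. Each $g\in T^4$ has $|V\cap gV|>v/2$, so $|T^4|<2v$. By (T1), $4|T|-3<2v$, whence $|T|\le(v+1)/2$. Therefore
$$E(V)\le\tfrac78v^3+\tfrac18v^2|T|\le0.95\,v^3.$$
Now (2) gives $|U|+2v\ge|UV|\ge|U|/\sqrt{0.95}\ge1.025\,|U|$. ∎

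## 4. Reduction to sets of comparable size

The following proposition is proved in Sections 5–7.

**Proposition 7.** *There is an absolute constant $K_0$ such that, if $n\ge K_0$, $p(G)\ge K_0n$, $n\le|A|,|B|\le240n$ and $d(A,B)\le\min(|A|,|B|)-4$, then $(A,B)$ is a progression pair.*

The next lemma carries the structure from atoms back to the original sets.

**Lemma 8.** *Let $L=\langle YY^{-1}\rangle$ and $d=d(X,Y)$. Suppose that $|X|,|Y|,|L|-|XY|\ge\max(d+4,3)$ and $p(G)\ge400|Y|$. If $Y$ lies in a progression with at most $2|Y|-3$ terms, then $(X,Y)$ is a progression pair.*

*Proof.* Translate so that $Y=\{g^i:i\in I\}$, where $0,\ell\in I\subset[0,\ell]$ and $\ell\le2|Y|-4$. Then $I$ contains two consecutive integers, so $L=\langle g\rangle$. By (1) we may assume $X\subset L$. If $L$ is infinite, apply (T4). Otherwise identify $L$ with $\mathbb Z/q\mathbb Z$ and $g$ with $1$, and put $C=L\setminus(X+Y)$.

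Suppose $X$ misses $\ell$ consecutive residues. Then $(X,Y)$ lifts to $\mathbb Z$ with the same sumset size, and (T4) applies.

Suppose $C$ misses $\ell$ consecutive residues. Then $(C,-Y)$ lifts in the same way. We have $C-Y\subset L\setminus X$, so $d(C,-Y)\le d$. By (T4), $\ell\le|Y|+d$ and $C-Y$ contains $|C|+|Y|-1$ consecutive residues. So $X$ lies in the remaining $|X|+d+1$ consecutive residues, as required.

It remains to exclude the case where any $\ell$ consecutive residues meet both $X$ and $C$. The set $I$ occupies more than half of the classes modulo $\ell$, so $I+I$ occupies all of them. Hence $I+I+\{0,\ell,2\ell\}\supset[2\ell,3\ell)$, and each integer in this interval is a sum of four elements of $I$. Fix an integer $s$ with at least $|I|^2/(2\ell+1)\ge|Y|/4$ representations $s=i+i'$, where $i,i'\in I$.

Given $x\in X$, choose $w=w_1+\dots+w_4\in[2\ell,3\ell)$, with all $w_j\in I$, such that $x+s+w\in C$. For each representation $s=i+i'$, consider the walk
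$$x,\quad x+i,\quad x+i+w_1,\quad\dots,\quad x+i+w.$$
It starts in $X$ and ends outside $X$. So one of its last five terms lies in $\partial=(X+Y)\setminus X$. In each of these five positions, different $i$ give different residues. Hence $[x,x+4\ell)$ contains at least $|Y|/20$ points of $\partial$.

Thus any $5\ell$ consecutive residues contain at least $|Y|/20$ points of $\partial$. Since $q\ge200\ell$, we get $|\partial|\ge2|Y|$. But $|\partial|=|Y|+d<2|Y|$. ∎

**Proof of Theorem 1, given Proposition 7.** Take $K\ge\max(K_0,32000)$. Put $d=d(A,B)$ and assume $1\in A\cap B$. By (1), $A\subset L$.

Lemma 5 gives $U$ and $B'\in\{B,B^{-1}\}$ with
$$|U|,\ |L\setminus UB'|\ge n,\qquad d(U,B')\le d,\qquad E(U)\le n|U|^2.$$
By Lemma 6, $|U|\le80|B|$. So $|UB'|<p(G)$, and (1) gives $\langle U\rangle=L$.

Apply Lemma 5 again, to $X=B'^{-1}$ and $S=U^{-1}$. We get $V$ and $U'\in\{U,U^{-1}\}$ with $|V|\ge n$, $d(V,U')\le d$ and $E(V)\le n|V|^2$. Lemma 6 gives first $|V|\le80|U|$ and then $|U|\le80|V|$. By (2), $|U||V|/n\le|U|+|V|+n$, so $\min(|U|,|V|)\le3n$. Hence $|U|,|V|\le240n$.

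By Proposition 7, $U$ lies in a progression with at most $|U|+d+1\le2|U|-3$ terms. By Lemma 8 applied to $(B'^{-1},U^{-1})$, the set $B$ lies in a progression with at most $2|B|-3$ terms. Lemma 8 applied to $(A,B)$ completes the proof. ∎

**Proof of Corollary 3.** Take $K'>486(K+3)^2$, with $K$ an integer. If $\min(|A|,|B|)\ge K$, use Theorem 1. Otherwise assume by symmetry that $|A|<K$. Theorem 2 puts $A$ in a left coset of a cyclic group. By (1), $B$ lies in a right coset of that group, and (T4) applies.

If $A=B$, then $A$ contains two consecutive terms of each covering progression. So $\langle AA^{-1}\rangle$ equals both $\langle g\rangle$ and $a\langle g\rangle a^{-1}$, giving $aga^{-1}=g^{\pm1}$. ∎

**Proof of Corollary 4.** Let $U$ be a $k$-atom. Theorem 1 applies to $(U,S)$ with $d=\kappa_k(S)-|S|$, and gives the first assertion. The product of the two covering progressions has $|US|+d+1\le|\langle S\rangle|$ terms, so these terms are distinct. Deleting the last element of $U$ therefore deletes the last element of $US$. If $|U|>k$, this contradicts the minimality of $U$. ∎

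## 5. Finite inequalities

Let $Q$ be any group, possibly with small torsion. Call a pair $(X,Y)$ of finite nonempty subsets *wide* if $\langle X^{-1}X,YY^{-1}\rangle$ is infinite.

**Lemma 9.** *If $(X,Y)$ is wide, then $|XY|\,(1/|X|+1/|Y|)\ge3$. Suppose equality holds. Then, for some finite subgroup $H$, $X$ is a union of left $H$-cosets, $Y$ is a union of right $H$-cosets, and either*

- *(a) one of $X,Y$ is a single coset, or*
- *(b) $|X|=|Y|=2|H|$ and $|XY|=3|H|$.*

*Moreover, in the case of equality, $xY\subset XY$ implies $x\in X$, and $Xy\subset XY$ implies $y\in Y$.*

*Proof.* Assume $1\in X\cap Y$ and $r=|X|\ge s=|Y|$.

Suppose $H=\langle Y\rangle$ is finite. Then $X$ meets at least two left cosets of $H$, so $|XY|\ge\max(r,2s)$. This proves the inequality. Equality forces $|XY|=r=2s$. Then $XY=X=XH$, so $Y=H$ and $X$ consists of two cosets. Clearly $xH\subset X$ implies $x\in X$. The right stabiliser of $X$ contains $H$ and is contained in $X$. It differs from $X$ by wideness, so it equals $H=Y$.

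Suppose $\langle Y\rangle$ is infinite. By (T2),
$$|XY|\Big(\frac1r+\frac1s\Big)\ge\Big(r+\frac s2\Big)\Big(\frac1r+\frac1s\Big)=3+\frac{(r-s)(2r-s)}{2rs}.$$
Equality forces $r=s$, $|XY|=3r/2$ and $Y=H\cup Hy$ for a finite subgroup $H$. By (T2), no proper superset $X'$ of $X$ has $X'Y=XY$. In particular $XH=X$, which gives (b). Since $r=s$, the first case with the roles reversed shows that $\langle X\rangle$ is infinite. So $Y$ cannot be enlarged either. ∎

Now let $\varphi:X\to[0,\infty)$ and $\psi:Y\to[0,\infty)$ have sums $\alpha$ and $\beta$. Let $w$ be a function on $XY$ with $w(xy)\ge\varphi(x)+\psi(y)$ for all $x\in X$ and $y\in Y$. Write $w(T)=\sum_{t\in T\cap XY}w(t)$. Whether or not the pair is wide,
$$w(XY)\ge\alpha+\beta.\tag{3}$$
Indeed, if $|X|\le|Y|$ and $x$ maximises $\varphi$, then $w(xY)\ge|Y|\varphi(x)+\beta\ge\alpha+\beta$. The other case is symmetric.

**Lemma 10.** *If $(X,Y)$ is wide, then $w(XY)\ge\alpha+\beta+\min(\alpha,\beta)$. If equality holds and $\varphi,\psi$ are strictly positive, then equality holds in Lemma 9.*

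*Proof.* We use induction on $|X|+|Y|$. Let $X^+,Y^+$ be the supports of $\varphi,\psi$.

First suppose that $\varphi$ or $\psi$ vanishes somewhere. If a support is empty, use (3). If $(X^+,Y^+)$ is wide, use the induction hypothesis. Otherwise translate so that both supports lie in a finite subgroup $H$. By wideness and symmetry, we may assume there is $x\in X\setminus H$. Then $w(H)\ge\alpha+\beta$ by (3), and $w(xH)\ge w(xY^+)\ge\beta$.

Now suppose that both functions are strictly positive. Subtract $t/|X|$ from $\varphi$, $t/|Y|$ from $\psi$, and $t/|X|+t/|Y|$ from $w$. Here $t>0$ is chosen as large as possible with $\varphi,\psi$ remaining nonnegative. The first case applies to the new functions and gives
$$w(XY)\ge\alpha+\beta+\min(\alpha,\beta)+t\Big(\frac{|XY|}{|X|}+\frac{|XY|}{|Y|}-3\Big).$$
Both assertions follow from Lemma 9. ∎

One equality case will lead to the Klein bottle group, where we need an exact count.

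**Lemma 11.** *Let $A_0,A_1,B_0,B_1\subset\mathbb Z$ be finite sets, each containing both even and odd numbers. Put*
$$\Sigma=\{(i+(-1)^kj,\ k):\ i,j\in\{0,1\},\ k\in A_i+B_j\}.$$
*Then $|\Sigma|\ge\frac32\sigma-\frac72$, where $\sigma=|A_0|+|A_1|+|B_0|+|B_1|$.*

*Proof.* Split $\Sigma$ according to the first coordinate and the parity of $k$. This gives six *fibres*, which we regard as sets of integers $k$.

For $p,q\in\{0,1\}$, let $A_i^p$ and $B_j^q$ be the parts of parity $p$ and $q$. Call the sixteen indexed sumsets $A_i^p+B_j^q$ *cells*. The four cells with given $(i,j)$ form a *block*. The fibres are as follows.

- Four *small* fibres are unions of two cells each: the even cells of block $(0,0)$, the even cells of $(1,1)$, the odd cells of $(0,1)$, and the odd cells of $(1,0)$.
- Two *large* fibres are unions of four cells each: the odd cells of $(0,0)$ and $(1,1)$, and the even cells of $(0,1)$ and $(1,0)$.

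Give a cell weight $1/2$ if its fibre is small, and $1/4$ if it is large. The total weight is $6$. The cells involving any one $A_i^p$ or $B_j^q$ have total weight $3/2$.

Let $\lambda_-$ be the total weight of the cells that miss the minimum of their fibre. Define $\lambda_+$ likewise for the maximum. Averaging over the cells in each fibre, and using $|A_i^p+B_j^q|\ge|A_i^p|+|B_j^q|-1$, gives
$$|\Sigma|\ge\tfrac32\sigma-6+\lambda_-+\lambda_+.$$
Negating all four sets exchanges $\lambda_-$ and $\lambda_+$, so it suffices to prove $\lambda_-\ge5/4$.

Put $\delta_i=\min A_i^1-\min A_i^0$ and $\epsilon_j=\min B_j^1-\min B_j^0$. These numbers are odd, hence nonzero. The even cells of block $(i,j)$ have equal minima exactly when $\delta_i=-\epsilon_j$. The odd cells do so exactly when $\delta_i=\epsilon_j$. So each block contributes at least $1/4$ to $\lambda_-$.

Suppose $\lambda_-<5/4$. Then each block contributes exactly $1/4$, so the two cells of each small fibre have equal minima. Thus
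$$\delta_0=\epsilon_1=-\delta_1=-\epsilon_0.$$
Put $a_i=\min A_i$ and $b_j=\min B_j$. Then $a_0,b_1$ have one parity and $a_1,b_0$ have the other. So $a_i+b_j$ always lies in the large fibre of block $(i,j)$.

One of the two cells of that block in that fibre contains the minimum of the fibre, so this minimum is $a_i+b_j$. Hence $a_0+b_0=a_1+b_1$ and $a_0+b_1=a_1+b_0$. This gives $a_0=a_1$, contradicting their parities. ∎

## 6. Covering by translates of one progression

Suppose that Proposition 7 is false. Choose a counterexample for each $K_0=1,2,\dots$ and take the ultraproduct along a nonprincipal ultrafilter. Denote the resulting objects by $G,A,B,n$.

A set is *internal* if it is an ultraproduct of sets. Results about finite sets are applied to internal sets coordinatewise, and cardinalities are nonstandard integers. The symbols $O,o,\gg$ refer to standard constants. From now on, "finite" means of standard finite size. We use countable saturation: an internal set covered by countably many internal sets is covered by finitely many of them.

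Here $n$ is unbounded and $n=o(p(G))$, where $p(G)$ is computed coordinatewise. So $G$ is torsion-free as an abstract group, and (T1) applies to every internal product set of size $O(n)$. Also
$$|AB|\le|A|+|B|+\min(|A|,|B|)-4\le\tfrac32(|A|+|B|)-4.\tag{4}$$

All sets and subgroups in this section are internal. Call a pair $(S,T)$ of nonempty sets *thin* if
$$|S|,|T|=O(n)\qquad\text{and}\qquad(\sqrt{|S|}+\sqrt{|T|})^2-|ST|\gg n.$$
Since $|ST|\ge\max(|S|,|T|)$, this forces $|S|,|T|\gg n$. By (4), $(A,B)$ is thin.

The next two lemmas are discrete forms of standard Brunn–Minkowski arguments; compare [JTZ].

**Lemma 12.** *Let $N$ be a subgroup. Suppose $A=\bigsqcup x_iA_i$ and $B=\bigsqcup B_jy_j$ are decompositions by finitely many left and right $N$-cosets, with $A_i,B_j\subset N$. Then some pair $(A_i,B_j)$ is thin.*

*Proof.* Suppose not. Put $a=\max|A_i|$ and $b=\max|B_j|$. Multiplying a largest $A_i$ by $B$ gives
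$$|AB|\ge\sum_j\big(\sqrt a+\sqrt{|B_j|}\big)^2-o(n)\ge|B|\big(1+\sqrt{a/b}\big)^2-o(n).$$
If $a/b\ge|A|/|B|$, this contradicts the thinness of $(A,B)$. Otherwise the symmetric estimate does. ∎

**Lemma 13.** *Let $(S,T)$ be a thin pair in a group $N$, and let $\pi:N\to N/Z$ be a quotient homomorphism. Suppose $p(N),p(N/Z)>|ST|$ and $|\pi(ST)|=o(n)$. Then some coset of $Z$ contains $\gg n$ elements of $S$ or of $T$.*

*Proof.* Let $a,b$ be the largest sizes of the fibres of $\pi$ on $S,T$. For $0\le t<1$, let $S_t$ be the set of cosets containing more than $ta$ elements of $S$. Define $T_t$ similarly, using $tb$. By (T1), each coset in $S_tT_t$ contains more than $t(a+b)-1$ elements of $ST$. Using (T1) in the quotient, we get
$$\begin{aligned}|ST|+|\pi(ST)|&\ge(a+b)\int_0^1|S_tT_t|\,dt\ \ge\ (a+b)\Big(\frac{|S|}a+\frac{|T|}b-1\Big)\\&\ge\big(\sqrt{|S|}+\sqrt{|T|}\big)^2-(a+b).\end{aligned}$$
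Hence $a+b\gg n$. ∎

We also use Ruzsa's covering argument. Let $|W|\gg n$. If $|AW|=O(n)$, a maximal disjoint family of translates $aW$, $a\in A$, shows that finitely many left translates of $WW^{-1}$ cover $A$. Likewise, if $|WB|=O(n)$, finitely many right translates of $W^{-1}W$ cover $B$. Applying these facts in turn gives the following, for $1\in P=P^{-1}$:

> **(5)** If a left translate of $P$ contains $\gg n$ elements of $A$, or a right translate of $P$ contains $\gg n$ elements of $B$, then finitely many left translates of $P^4$ cover $A$ and finitely many right translates of $P^4$ cover $B$.

**Lemma 14.** *There are $c\ne1$ and $\ell=O(n)$ such that $A$ is covered by finitely many left translates, and $B$ by finitely many right translates, of $\{c^i:|i|\le\ell\}$.*

*Proof.* Apply (T6), and let $J$ be the set of indices $i$ with $N_i$ unbounded. Put $N=\langle u_i:i\in J\rangle$, generated coordinatewise. Let $Z$ be its centre and let $W=N\cap H^4$. By (a) and (b), $J\neq\varnothing$ and $|W|\gg n$.

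By (c), $u_{\max J}$ commutes with every $u_i$, $i\in J$, since all the permitted numbers of occurrences are less than $1$. So $|Z\cap W|$ is unbounded, by (b). For $\pi:N\to N/Z$ it follows that
$$|\pi(W^4)|\le|W^5|/|Z\cap W|=o(n).$$

Also $p(N/Z)\ge p(N)$. To see this, let $Z_i$ be the upper central series of $N$. If $x$ has prime order $q$ in $Z_{i+1}/Z_i$, with $i\ge1$, then some commutator $[x,y]$ has order $q$ in $Z_i/Z_{i-1}$. So an element of order $q$ in $N/Z$ yields one in $Z$.

Since $|AW|,|WB|=O(n)$, finitely many left translates of $W^2$ cover $A$, and finitely many right translates cover $B$. Lemma 12 gives a thin pair $(A_i,B_j)$ in $N$. Its product is covered by finitely many sets $xW^4y$ with $x,y\in N$, so Lemma 13 applies. By (5) with $P=Z$, the set $A$ meets finitely many left cosets of $Z$, and $B$ meets finitely many right cosets.

Lemma 12 now gives a thin pair $(S,T)$ in the abelian group $Z$. Translate both sets to contain the identity. By the Plünnecke–Ruzsa inequalities, $S\cup T$ has bounded doubling. Apply (T7). The subgroup $F$ has size $O(n)$, so it is trivial. Thus $(S,T)$ lifts to a thin pair in a box $R\subset\mathbb Z^{O(1)}$ of size $O(n)$.

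The longest side of $R$ is unbounded, so the projection of $R+R$ along that side has size $o(n)$. By Lemma 13, some line in that direction contains $\gg n$ points of one of the lifted sets. Let $c$ be the image under $\phi$ of the corresponding basis vector. The side has length $O(n)$, so (5) completes the proof. ∎

## 7. Proof of Proposition 7

We keep the setting of Section 6, but subgroups need no longer be internal. Let $\Lambda$ be the additive group of nonstandard integers of size $O(n)$. For $u\ne1$, call
$$[u]=\{u^i:i\in\Lambda\}$$
a *line*. Since $n=o(p(G))$, it is a subgroup isomorphic to $\Lambda$. For standard $m\ge1$, the subgroup $[u^m]$ has index $m$ in $[u]$.

> **(6)** There is no line with $A$ in one of its left cosets and $B$ in one of its right cosets.

Otherwise, by saturation, all the exponents would be bounded by a fixed standard multiple of $n$. In almost every coordinate, $(A,B)$ would then lift to $\mathbb Z$ with the same product size. It would be a progression pair by (T4), contrary to our choice.

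Take $c$ from Lemma 14. Call a subgroup *admissible* if it contains $[c^m]$ for some standard $m\ge1$. The set $A$ meets finitely many left cosets of an admissible subgroup, and $B$ meets finitely many right cosets. The intersections are internal. Indeed, each coset of $[c^m]$ is a countable increasing union of internal sets, and by saturation one stage from each coset suffices to cover $A$, or $B$.

So (1) applies to admissible subgroups. Together with (4), it gives:

> **(7)** For an admissible subgroup, $A$ lies in one left coset if and only if $B$ lies in one right coset.

Suppose $A=A_0\sqcup A_1$ and $B=B_0\sqcup B_1$, with nonempty internal parts. Then:

> **(8)** The sets $A_0B_0$, $A_1B_1$ and $A_0B_1\cup A_1B_0$ are not pairwise disjoint.

For if they were, (T1) would give
$$|AB|\ge|A_0B_0|+|A_1B_1|+\tfrac12(|A_0B_1|+|A_1B_0|)\ge\tfrac32(|A|+|B|)-3,$$
contrary to (4).

Assume from now on that $1\in A\cap B$.

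### Step 1. The sets lie in the commensurator of $c$

Let $G_1$ consist of those $g$ with $gc^ig^{-1}=c^j$ for some nonzero standard integers $i,j$. This is an admissible subgroup. Let $P=\{c^i:|i|\le\ell\}$, with any $\ell=O(n)$. We claim that
$$|xPy\cap x'Py'|\gg n\quad\Longrightarrow\quad x^{-1}x',\ y'y^{-1}\in G_1.\tag{9}$$

Put $g=x^{-1}x'$ and $h=y'y^{-1}$. The equation $c^j=gc^ih$ has $\gg n$ solutions $(i,j)\in[-\ell,\ell]^2$. The difference $(i,j)$ of any two solutions satisfies
$$c^j=gc^ig^{-1}=h^{-1}c^ih.$$
Two such differences $(i,j),(i',j')$ satisfy $c^{ij'-i'j}=1$. So every nondegenerate triangle of solutions has area at least $p(G)/2$.

If the solutions were not collinear, a triangulation using all of them would show that there are at most $2+O(n^2/p(G))=o(n)$ of them. So they are collinear, and two of them are at bounded distance. Their difference is a nonzero standard vector. Both its coordinates are nonzero, since $c$ has infinite order. This proves (9).

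Suppose $A$ meets $r$ left cosets of $G_1$ and $B$ meets $s$ right cosets. By (9), the $rs$ products of the pieces have pairwise intersections of size $o(n)$. So (T1) gives $|AB|\ge s|A|+r|B|-o(n)$. By (4), $r$ and $s$ are not both at least $2$. By (7), $A,B\subset G_1$.

### Step 2. The sets normalise a line

If $gc^ig^{-1}=c^j$ as above, put $\Delta(g)=|j/i|$. This defines a homomorphism $G_1\to\mathbb Q_{>0}$ with admissible kernel. Split $A$ into $A_1,\dots,A_r$ and $B$ into $B_1,\dots,B_s$ by increasing values of $\Delta$.

Along a monotone lattice path from $(1,1)$ to $(r,s)$, the products $A_iB_j$ are disjoint. Choose such a path uniformly at random. Its row lengths form a uniformly random composition of $r+s-1$ into $r$ parts, so each has mean $(r+s-1)/r$. The columns behave similarly. As in the planar inequality of [GS], (T1) then gives
$$d(A,B)\ge\frac{s-1}r|A|+\frac{r-1}s|B|-(r+s-1).$$

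For $r=s=2$ this contradicts (4). For all other $r,s\ge2$ we have
$$\frac{s-1}r+\frac{r-1}s-1=\frac{(r-s)^2+(r-1)(s-1)-1}{rs}>0.$$
Since $r,s$ are standard and $n$ is unbounded, this again contradicts (4). By (7), $A,B\subset\ker\Delta$.

The group $\Gamma=\langle A,B,[c]\rangle$ is generated by $[c]$ and finitely many elements of $\ker\Delta$. So for a suitable standard $m\geq1$, every element of $\Gamma$ conjugates $z=c^m$ to $z^{\pm1}$. Thus $D=[z]$ is normal in $\Gamma$.

Let $\pi:\Gamma\to Q=\Gamma/D$ be the quotient map. For $H\le Q$, write $\widetilde H=\pi^{-1}(H)$.

**Lemma 15.** *Let $H\le Q$ have finite order $h$. Then $g\mapsto g^h$ is an isomorphism $\widetilde H\to D$, and $\widetilde H=[u]$, where $u\in\widetilde H$ satisfies $u^h=z$.*

*Proof.* If $1\ne g\in\widetilde H$, then $g^h$ is a nontrivial element of $D$ commuting with $g$. So $g$ cannot invert $D$. Hence $D$ is central in $\widetilde H$. As in [BPS], Schur's theorem shows that the commutator subgroup of $\widetilde H$ is finite, and therefore trivial.

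So $g\mapsto g^h$ is an injective homomorphism into $D$. The subgroup $[z^h]$ has index $h$ both in its image and in $D$, so the map is onto. Finally, $[u]=\bigcup_{0\le i<h}u^iD$ lies in $\widetilde H$ and maps onto $D$, so it equals $\widetilde H$. ∎

### Step 3. Weights on the quotient

The sets $X=\pi(A)$ and $Y=\pi(B)$ are finite. By Lemma 15 and (6), the pair $(X,Y)$ is wide.

Let $\varphi(x),\psi(y),w(t)$ be the standard parts of
$$|A\cap\pi^{-1}(x)|/n,\qquad|B\cap\pi^{-1}(y)|/n,\qquad|AB\cap\pi^{-1}(t)|/n.$$
By (T1), $w(xy)\ge\varphi(x)+\psi(y)$ for all $x\in X$ and $y\in Y$, including those of weight zero. In the notation of Section 5, we have $\alpha,\beta\ge1$, and (4) gives
$$w(XY)\le\alpha+\beta+\min(\alpha,\beta).\tag{10}$$
Let $X^+,Y^+$ be the supports of $\varphi,\psi$. Translating $A$ and $B$ within $\Gamma$, we may assume $1\in X^+\cap Y^+$.

**Case I: $H=\langle X^+,Y^+\rangle$ is finite.** By wideness and (7), neither $X$ nor $Y$ lies in $H$. Take any $x\in X\setminus H$ and $y\in Y\setminus H$.

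By (3), $w(H)\ge\alpha+\beta$. The sets $xY^+$ and $X^+y$ lie outside $H$. The function $w$ is positive on both, and they have weight at least $\beta$ and $\alpha$ respectively. So (10) forces $w(H)=\alpha+\beta$, and the support of $w$ outside $H$ is exactly
$$T=xY^+=X^+y.$$
Since $x$ and $y$ were arbitrary, $X\subset H\cup xH$ and $Y\subset H\cup Hy$.

If $Y^+$ met two right cosets of $\langle X^+\rangle$, splitting it and applying (3) would give $w(H)\ge2\alpha+\beta$. So $\langle X^+\rangle=H$, and likewise $\langle Y^+\rangle=H$. Therefore
$$xHx^{-1}=\langle TT^{-1}\rangle=H,$$
and $Hy=xH$. By wideness, the cosets $H$, $xH$ and $x^2H=xHy$ are distinct. Splitting $A$ and $B$ by cosets of $\widetilde H$ now contradicts (8).

**Case II: $(X^+,Y^+)$ is wide.** By (10), equality holds in Lemma 10 for $(X^+,Y^+)$, and $w$ vanishes outside $X^+Y^+$. So equality holds in Lemma 9 for this pair, and $XY^+\cup X^+Y\subset X^+Y^+$. The last assertion of Lemma 9 gives $X=X^+$ and $Y=Y^+$.

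Alternative (a) of that lemma is excluded by (7) and wideness. So, for some finite subgroup $H$,
$$X=H\sqcup xH,\qquad Y=H\sqcup Hy,\qquad|XY|=3|H|.$$

### Step 4. The remaining configuration

We have $XY=(H\cup xHy)\sqcup(xH\cup Hy)$. Apply (8) with each of the two labellings of the parts of $B$. It shows that both $H\cap xHy$ and $xH\cap Hy$ are nonempty. Each is then a right coset of $F=H\cap xHx^{-1}$. So $3|H|=4|H|-2|F|$, and $[H:F]=2$.

The same two intersections give $y\in Hx^{-1}H\cap HxH$. Write $x^{-1}=h_1xh_2$ with $h_1,h_2\in H$, and replace $x$ by $xh_1$. This does not change $xH$ or $F$, and now $x^2\in H$. It follows that $x^2\in F$ and $xFx^{-1}=F$. Hence $H'=F\cup xF$ is a subgroup of order $|H|$.

By Lemma 15, $\widetilde H=[u]$ and $\widetilde{H'}=[u']$, with $u^{|H|}=u'^{|H|}=z$. The elements $u^2,u'^2\in\widetilde F$ have the same $|F|$-th power, so they are equal. Put $v=u'u^{-1}$. Then
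$$uvu^{-1}=uu'u^{-2}=uu'^{-1}=v^{-1}.$$

The group $\langle H,H'\rangle$ contains $X\cup Y$, so it is infinite. Its quotient by the normal subgroup $F$ is generated by the images of $u$ and $u'$, which are involutions. This quotient is therefore infinite dihedral, and $v$ has infinite order in it. So the cosets $v^i\widetilde H$, for standard $i\in\mathbb Z$, are distinct.

We have $A\subset\widetilde H\cup v\widetilde H$. Since $\widetilde Hv\widetilde H=\widetilde Hv\cup\widetilde Hv^{-1}$, we also have $B\subset\widetilde H\cup\widetilde Hv^{\pm1}$ for one choice of sign. Replacing $B$ by $Bv$ if the sign is negative, we can write
$$A=\{v^iu^k:i\in\{0,1\},\ k\in A_i\},\qquad B=\{u^kv^j:j\in\{0,1\},\ k\in B_j\},$$
with internal sets $A_i,B_j\subset\Lambda$. Each of these four sets contains both parities, because $X$ and $Y$ are unions of full $H$-cosets and $\widetilde F=[u^2]$.

Finally, $v^iu^kv^j=v^{\,i+(-1)^kj}u^k$. So $AB$ is in internal bijection with the set $\Sigma$ of Lemma 11, and
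$$|AB|\ge\tfrac32(|A|+|B|)-\tfrac72.$$
This contradicts (4). Proposition 7 follows, and with it Theorem 1 and Corollaries 3 and 4. ∎
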